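\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tr}{\operatorname{tr}}

\title{On the universality of perfect lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\sl Abstract: We show that every rational polytope is a cell in Voronoi's
theory of perfect lattices, with the packing density given by an increasing
function of the distance to the origin. The spaces of dense lattice packings
have components of every finite homotopy type, every real number field is the
field of definition of a eutactic lattice, and it is PSPACE-hard to decide
whether two lattice packings can be joined above a given density.}
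\vskip.5cm

\section{Main result}

A Euclidean lattice $\Lambda=(L,q)$ of dimension $d$ consists of a lattice $L$
in a $d$-dimensional real vector space and a positive definite quadratic form
$q$. Its \emph{minimum} is the least value of $q$ on $L\setminus\{0\}$,
attained at the \emph{minimal vectors}. It is \emph{perfect} if its minimum
and its minimal vectors determine $q$. The density $\Delta(\Lambda)$ of the
associated sphere packing is a continuous function on the space $\mathcal L_d$
of similarity classes, and we set
$$\mathcal L_d(\delta)=\{\Lambda\in\mathcal L_d\ \vert\ \Delta(\Lambda)>\delta\}.$$
Local maxima of $\Delta$ are called \emph{extreme}. A lattice is
\emph{eutactic} if the differential of $\log\det$ at $q$ has the form
$h\mapsto\sum_v\mu_vh(v)$, where $v$ runs over the minimal vectors and all
$\mu_v$ are strictly positive. By Voronoi's theorem, a lattice is extreme if
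and only if it is perfect and eutactic, see \cite{M}. Eutactic lattices are the
critical points of $\Delta$ in the sense of topological Morse theory \cite{A1}.

These notions are organised by the \emph{Ryshkov polyhedron}
$$\mathcal R(L)=\{q\ \vert\ q(v)\geq 1\hbox{ for all }v\in L\setminus\{0\}\}.$$
It is a locally finite polyhedron whose vertices are the perfect forms of
minimum $1$, see \cite{Sch}. Its proper faces correspond to the minimal classes
of \cite{M}, and its bounded faces are the cells of the well-rounded retract of
$\mathrm{GL}_d(\Z)$, see \cite{A2}.

Bacher \cite{B} proved that the number $p_d$ of similarity classes of perfect
lattices lies eventually between $e^{d^{1-\epsilon}}$ and $e^{d^{3+\epsilon}}$.
Van Woerden \cite{W} lowered the upper bound to $e^{O(d^2\log d)}$, and
Moshchevitin \cite{Mo1} raised the lower bound to
$e^{\frac12d^2\log d-O(d^2)}$. These results say how many perfect lattices
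there are, but not how they fit together or what the density looks like between
them. Bacher expected a classification to be hopeless already for integral
lattices of minimum $4$. For perfect lattices in general, the following theorem
gives such pessimism a precise meaning. The lattice packing problem contains,
as an isolated piece, the problem of maximising the Euclidean norm on an
arbitrary rational polytope.

\begin{thm}\label{thmmain}
Let $P\subset\R^n$ be a non-empty rational polytope. For every sufficiently
large $d$ there exist $\epsilon>0$ and $\Delta_0>\Delta_1\geq 2^{-d-7}$ such
that at least $e^{\frac12d^2\log d-O(d^2)}$ connected components $\mathcal U$
of $\mathcal L_d(\Delta_1)$ have the following properties.
\begin{enumerate}
\item[(i)] There is an affine isomorphism from $P$ onto a face of a Ryshkov
polyhedron such that the corresponding lattices $\Lambda_x$, $x\in P$, are
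pairwise non-similar and belong to $\mathcal U$. In particular, $\Lambda_x$ is
perfect if and only if $x$ is a vertex of $P$.
\item[(ii)] We have $\Delta(\Lambda_x)=\Delta_0/\sqrt{1-\epsilon^2|x|^2}$.
\item[(iii)] There is a strong deformation retraction $(H_t)_{0\leq t\leq1}$
of $\mathcal U$ onto $\{\Lambda_x\}_{x\in P}$ such that
$\Delta(H_t\Lambda)>\Delta(\Lambda)$ whenever $t>0$ and
$\Lambda\notin\{\Lambda_x\}_{x\in P}$.
\end{enumerate}
\end{thm}

The extreme lattices in $\mathcal U$ correspond therefore exactly to the local
maxima of $|x|$ on $P$. All this happens within a constant factor of the
Minkowski--Hlawka density. If $P$ is a point, we recover the lower bound of
\cite{Mo1} for extreme lattices. If $P=[1,2]$, we recover the lower bound of
\cite{Mo2} for perfect lattices which are not eutactic. We do not improve the
constant $\frac12$ in these bounds.

The construction has consequences in topology, arithmetic and complexity.

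\begin{thm}\label{thmtop}
Let $\mathcal K$ be a finite connected simplicial complex. For every
sufficiently large $d$ there exists $\delta\geq2^{-d-7}$ such that
$\mathcal L_d(\delta)$ has at least $e^{\frac12d^2\log d-O(d^2)}$ connected
components which are homotopy equivalent to $\mathcal K$.
\end{thm}

The \emph{field of definition} of $(L,q)$, scaled to have minimum $1$, is the
field generated by $q(L)$. It is $\Q$ for perfect lattices. Berg\'e and
Martinet \cite{BM} proved that it is a number field for eutactic lattices.
There is no further restriction:

\begin{thm}\label{thmfield}
Every number field $K\subset\R$ is the field of definition of a eutactic
lattice in every sufficiently large dimension.
\end{thm}

\begin{thm}\label{thmhard}
The following problem is PSPACE-hard. Given rational Gram matrices of two
extreme lattices of the same dimension $d$ and a rational number $\gamma$,
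decide whether they are joined in $\mathcal L_d$ by a path along which
$\min(\Lambda)^d/\det(\Lambda)>\gamma$.
\end{thm}

The models for these statements are Mn\"ev's theorem on realisation spaces
\cite{Mn} and the universality of travelling salesman and transportation
polytopes \cite{BS,DO}. We know of no earlier result of this kind for lattice
packings.

The proof starts with the root lattice $A_d$. We keep most roots at length $1$
and let a few vary. Each inequality defining $P$ is then imposed by adjoining
one vector to $A_d$. The main point, Proposition \ref{propplant}, is that this
can be done without creating any other short vector. The roots of fixed length
are in a strict equilibrium, and this isolates the resulting face from the rest
of $\mathcal L_d(\Delta_1)$. Finally we pass to generic overlattices of large
prime index. This last step is the argument of \cite{Mo1}, applied to our
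lattice instead of $A_d$.

\section{Quadratic forms on the root lattice $A_d$}

Let $I$ be an ordered set of $d+1$ indices, $E\subset\R^I$ the hyperplane of
vectors with coordinate sum $0$, and $A_d=E\cap\Z^I$. The \emph{roots} are the
vectors $r_{ij}=e_i-e_j$, $i\neq j$. A quadratic form $h$ on $E$ is determined
by its values on the roots $r_{ij}$, $i<j$, and these values are arbitrary:
\begin{equation}\label{eqh}
h(v)=-\sum_{i<j}h(r_{ij})v_iv_j.
\end{equation}
We use the \emph{slacks} $s_{ij}=q(r_{ij})-1$ as coordinates of a form $q$, and
view $s$ as a symmetric matrix with zero diagonal. If $\pi$ is the orthogonal
projection onto $E$ and $T_s$ is the endomorphism $1-\pi s$ of $E$, then
\begin{equation}\label{eqq}
q(v)=\frac12|v|^2-\sum_{i<j}s_{ij}v_iv_j=\frac12\langle v,T_sv\rangle.
\end{equation}
The number $\|s\|=\max_i\sum_j|s_{ij}|$ bounds the operator norm of $s$. We put
$\det q=\det T_s$. For a fixed lattice $L\subset E$, the density of $(L,q)$ is
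proportional to $(\min q)^{d/2}(\det q)^{-1/2}$. We write
$$\lambda_{ij}(s)=\frac{\partial\log\det T_s}{\partial s_{ij}}.$$

\begin{lem}\label{lemlip}
If $\|s\|,\|s'\|\leq\frac14$, then
$|\lambda_{ij}(s)-\lambda_{ij}(s')|\leq4\|s-s'\|$.
\end{lem}

\begin{proof}
We have $\lambda_{ij}(s)=-2\langle\pi e_i,T_s^{-1}\pi e_j\rangle$. The operator
$T_s^{-1}-T_{s'}^{-1}=T_s^{-1}(T_{s'}-T_s)T_{s'}^{-1}$ has norm at most
$\frac{16}{9}\|s-s'\|$.
\end{proof}

We fix a partition $I=B\cup C$ into sets of sizes
$$b\geq2\qquad\hbox{and}\qquad c\geq20b,$$
so that $c<d<\frac{21}{20}c$. A pair $\{i,j\}$, its root and its slack are
\emph{free} if $i,j\in B$, and \emph{frozen} otherwise.

Let $E_C$ be the space of vectors of $E$ supported by $C$. The vectors
$f_i=e_i-\frac1c\sum_{j\in C}e_j$, $i\in B$, form a basis of a complement of
$E_C$ in $E$. Let $Z$ be the space of real symmetric $B\times B$ matrices with
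zero diagonal, and put $g=\frac{c+1}{2c}$. For $X\in Z$ we define a form $q_X$
by three conditions: it equals $\frac12|v|^2$ on $E_C$, the vectors $f_i$ are
$q_X$-orthogonal to $E_C$, and their Gram matrix is $g(1+X)$. We denote by
$s^0$ the slacks of $q_0$.

\begin{lem}\label{lembase}
(i) The frozen slacks of $q_X$ vanish and its free slacks are
$\frac1c-2gX_{ij}$. Every form with vanishing frozen slacks is thus $q_X$ for a
unique $X\in Z$.

(ii) We have $\det q_X=\det q_0\cdot\det(1+X)$.

(iii) We have $\lambda_{ij}(s^0)=0$ for free pairs and
$\lambda_{ij}(s^0)\geq\frac1c$ for frozen pairs.
\end{lem}

\begin{proof}
For $i\in B$ and $j\in C$, the vector $r_{ij}-f_i$ lies in $E_C$ and has value
$\frac{c-1}{2c}=1-g$. For $i,j\in B$ we have $r_{ij}=f_i-f_j$. This proves (i),
and (ii) is clear.

The derivative of $\log\det$ at $q_0$ in the direction $h$ is the sum of the
values of $h$ on a $q_0$-orthonormal basis. The subspace $E_C$ contributes
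$\frac2c\Sigma$, where $\Sigma=\sum_{j<k\in C}h(r_{jk})$. By (\ref{eqh}), the
index $i\in B$ contributes
$$\frac1gh(f_i)=\frac1g\Big(\frac1c\sum_{j\in C}h(r_{ij})-\frac1{c^2}\Sigma\Big).$$
Thus $\lambda_{ij}(s^0)$ equals $0$, $\frac2{c+1}$ or
$\frac2c(1-\frac b{c+1})$, according as $\{i,j\}$ has two, one or no elements
in $B$.
\end{proof}

\section{Overlattices with prescribed short vectors}

We write $|u|_1$ for the sum of the absolute values of the coordinates of $u$.

\begin{prop}\label{propplant}
Let $p$ be a positive multiple of $8$. For $k=1,\dots,M$, let
$u_k\in\frac1p\Z^B$ and $\nu_k\in\frac1{p^2}\Z$ satisfy $|u_k|_1\leq\frac18$
and $|\nu_k-1|\leq\frac1{16}$. Suppose that $c\geq64M\log_2p$. Then there exist
$w_1,\dots,w_M\in\frac1pA_d$ with the following properties.
\begin{enumerate}
\item[(i)] The restriction of $w_k$ to $B$ is $u_k$, and
$\frac12|w_k|^2=\nu_k$.
\item[(ii)] All coordinates of $w_k$ lie in $[-\frac18,\frac18]$. The
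restrictions of the vectors $w_k$ to $C$ have disjoint supports, and each of
them has a coordinate $\frac18$.
\item[(iii)] Every non-zero vector $v$ of $L=A_d+\sum_k\Z w_k$, other than the
roots and the vectors $\pm w_k$, satisfies $\frac12|v|^2\geq\frac32$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal T$ consist of $\frac18$ and of all numbers $2^j/p<\frac18$ with
$j\geq0$. Its least element is $\frac1p$, consecutive elements have ratio at
most $2$, and
$$\frac38\leq24\sum_{\tau\in\mathcal T}\tau^2<\frac78.$$
Let $m_k$ be the coordinate sum of $u_k$. The number
$$\nu_k-\frac12\big(|u_k|^2+m_k^2\big)-24\sum_{\tau\in\mathcal T}\tau^2$$
lies in $[0,\frac{11}{16}]$. It belongs to $\frac1{p^2}\Z$ because
$|pu_k|^2+(pm_k)^2$ is even. Subtract from it the largest possible multiple of
$\frac1{64}$, and expand $p^2$ times the remainder in base $4$. We obtain
$$\nu_k=\frac12\big(|u_k|^2+m_k^2\big)+\sum_{\tau\in\mathcal T}n_\tau\tau^2$$
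with integers $24\leq n_{1/8}\leq68$ and $24\leq n_\tau\leq27$ for
$\tau<\frac18$.

We define $w_k$ by appending a \emph{tail} to $u_k$. The tail consists of one
coordinate $-m_k$ and, for every $\tau\in\mathcal T$, of $n_\tau$ coordinates
$\tau$ and $n_\tau$ coordinates $-\tau$. Its length is at most
$137+54(\log_2p-2)\leq64\log_2p$. We can therefore place the $M$ tails on
disjoint subsets of $C$, all other coordinates being $0$. This gives (i) and
(ii).

Write $v\in L$ as $v=a+\sum_kt_kw_k$ with $a\in A_d$ and integers
$|t_k|\leq p/2$.

Suppose that $|t_k|\geq2$ for some $k$. The least $\tau\in\mathcal T$ with
$|t_k|\tau\geq\frac14$ satisfies $|t_k|\tau\leq\frac12$. Hence $v$ has $48$
coordinates at distance at least $\frac14$ from $\Z$, and
$\frac12|v|^2\geq\frac32$.

Suppose now that $|t_k|\leq1$ for all $k$. Every tail with $t_k\neq0$
contributes at least $\nu_k-\frac12|u_k|^2>\frac34$ to $\frac12|v|^2$. We are
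thus done if two coefficients $t_k$ are non-zero. If $v=a\pm w_k$ with
$a\neq0$, then
$$\frac12|v|^2\geq\nu_k+\frac12|a|^2-\frac18|a|_1\geq\nu_k+\frac38|a|^2
\geq\frac{15}{16}+\frac34>\frac32.$$
Finally, a non-zero vector $a\in A_d$ which is not a root has
$\frac12|a|^2\geq2$.
\end{proof}

\section{Faces defined by systems of inequalities}\label{sectfaces}

We write $X[u]=u^{\top}Xu$. A \emph{system} is a family of inequalities
$$X[u_k]\geq\beta_k,\qquad k=1,\dots,M,$$
in the unknown $X\in Z$, where $u_k\in\Q^B$ and $\beta_k\in\Q$ have a common
denominator $D$ and satisfy
\begin{equation}\label{eqsystem}
|u_k|_1\leq\frac18,\qquad|\beta_k|\leq\frac1c,\qquad c\geq64M\log_2(8cD).
\end{equation}
We denote by $\Pi\subset Z$ its set of solutions. We apply Proposition
\ref{propplant} with
$$p=8cD,\qquad\nu_k=1+\frac1c\sum_{i<j\in B}u_{k,i}u_{k,j}-g\beta_k$$
and obtain vectors $w_k$ and a lattice $L$. By (\ref{eqq}) and Lemma
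\ref{lembase}(i),
\begin{equation}\label{eqw}
q_X(w_k)=1+g\big(X[u_k]-\beta_k\big).
\end{equation}

We call the roots and the vectors $\pm w_k$ \emph{special}. A lattice
$L'\subset E$ containing $L$ is \emph{admissible} if all its non-zero vectors
with $q_0(v)\leq1+\frac4c$ are special. We have $\|s^0\|\leq\frac1{20}$, so
$q_0(v)\geq\frac{19}{20}\cdot\frac12|v|^2$. Proposition \ref{propplant}(iii)
shows thus that $L$ itself is admissible.

Let $W$ be the set of forms whose slacks satisfy $\|s-s^0\|\leq\frac1{4c}$.

\begin{lem}\label{lemspecial}
If $L'$ is admissible and $q\in W$, then the special vectors are exactly the
non-zero vectors $v\in L'$ with $q(v)<1+\frac2c$.
\end{lem}

\begin{proof}
Formula (\ref{eqq}) gives $|q(v)-q_0(v)|\leq\frac1{2c}q_0(v)$. We have
$q_0\leq1+\frac1c$ on special vectors and $q_0>1+\frac4c$ on all other non-zero
vectors of $L'$.
\end{proof}

\begin{prop}\label{propface}
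Suppose that $\Pi$ is non-empty and that $q_X\in W$ for all $X\in\Pi$. Then
$F=\{q_X\ \vert\ X\in\Pi\}$ is a face of $\mathcal R(L')$ for every admissible
$L'$.
\end{prop}

\begin{proof}
The forms in $\mathcal R(L')$ with vanishing frozen slacks constitute a face.
This face is contained in $F$ by Lemma \ref{lembase}(i) and (\ref{eqw}).
Conversely, let $X\in\Pi$. The free slacks of $q_X$ are at least $\frac3{4c}$,
and $q_X(w_k)\geq1$ by (\ref{eqw}). Lemma \ref{lemspecial} shows that
$q_X\in\mathcal R(L')$.
\end{proof}

\subsection{The system of a polytope}\label{sectpol}

Let $P=\{x\in\R^n\ \vert\ \langle a_l,x\rangle\geq\alpha_l,\ l=1,\dots,m\}$ be
a non-empty polytope, with $n\geq1$, $a_l\in\Z^n\setminus\{0\}$ and
$\alpha_l\in\Z$. We take $B=\{0,\dots,n\}$ and use the following pairs
$(u,\beta)$:
$$\begin{array}{c|c|c}
u&\beta&\hbox{range}\\
\hline
\theta(e_i+e_j),\ \theta(e_i-e_j)&0&1\leq i<j\leq n\\
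\theta(1,a_l)&2\theta^2\epsilon\alpha_l&1\leq l\leq m\\
\theta(i+1)e_i&0&0\leq i\leq n
\end{array}$$
Here $\theta$ is the largest reciprocal of a positive integer such that
$|u|_1\leq\frac18$ in all cases. The number $\epsilon>0$ is chosen below.

The first row forces $X_{ij}=0$ for $1\leq i<j\leq n$. The second row then says
that $(X_{01},\dots,X_{0n})\in\epsilon P$. The last row imposes no condition
and serves only to label the elements of $B$. Thus $\Pi$ consists of the
matrices
\begin{equation}\label{eqarrow}
X(x)=\begin{pmatrix}0&\epsilon x^{\top}\\ \epsilon x&0\end{pmatrix},\quad x\in P,
\qquad\hbox{and}\qquad\det(1+X(x))=1-\epsilon^2|x|^2.
\end{equation}

Hoffman's theorem \cite{H} bounds the distance from a point to the solution set
of a solvable system of linear inequalities by a constant times the largest
violation. The constant does not depend on the right-hand sides. There is
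therefore an integer $\kappa\geq1$, depending only on the vectors $u_k$, such
that the point $X'\in\Pi$ nearest to $X\in Z$ in the Euclidean metric satisfies
\begin{equation}\label{eqhoffman}
\sum_{i<j}|X_{ij}-X'_{ij}|\leq\kappa\max\big(0,\max_k(\beta_k-X[u_k])\big).
\end{equation}
We fix a positive integer $R$ bounding all $|\alpha_l|$ and all $|x|$ for
$x\in P$, and we set
$$\eta=\frac1{24\kappa d^2},\qquad\epsilon=\frac{\eta}{4R}.$$
Then $|\beta_k|\leq\frac1c$. The number $M$ does not depend on $d$, and we can
take $D=96\kappa Rd^2\theta^{-2}$. The condition $c\geq20b$ and the conditions
(\ref{eqsystem}) hold therefore for all large $d$.

Let $U$ be the box of forms with $|s_{ij}-s^0_{ij}|\leq\eta$ for all pairs. The
slacks of a form in $F$ differ from $s^0$ by at most $\eta/2$. We have thus
$F\subset U\subset W$, and Proposition \ref{propface} applies. We work with
this system in Sections \ref{sectiso} and \ref{sectdet}.

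\section{Isomorphic lattices}\label{sectiso}

\begin{prop}\label{propiso}
Let $L',L''$ be admissible and let $q',q''\in W$. Up to sign, every isometry
$\phi$ from $(L',q')$ onto $(L'',q'')$ is a permutation of coordinates which
fixes every element of $B$.
\end{prop}

\begin{proof}
By Lemma \ref{lemspecial}, $\phi$ permutes the special vectors. Every root is a
sum of two special vectors. This fails for $w_k$: looking modulo $\Z$ at a
coordinate $\frac18$ of its tail, we see that one summand would be $w_k$ and the
other $0$. Hence $\phi$ is an automorphism of the root system $A_d$, that is, a
permutation of coordinates up to sign.

In $W$, the free slacks are exactly those exceeding $\frac1{2c}$. The
permutation preserves therefore $B$. The vectors $w_k$ with exactly one
non-zero coordinate in $B$ come from the last row of the table, and the
absolute value of this coordinate determines its position. Every element of $B$
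is thus fixed.
\end{proof}

Such a map $\phi$ does not change the free slacks of any form, and it fixes all
forms $q_X$.

\section{The determinant near the face}\label{sectdet}

Let $L'$ be admissible. For $q\in U\cap\mathcal R(L')$ we denote by $\sigma(q)$
the sum of the frozen slacks. These are non-negative, and $\sigma(q)=0$ if and
only if $q\in F$. Let $X\in Z$ be such that $q$ and $q_X$ have the same free
slacks, and let $X'\in\Pi$ be nearest to $X$. Then $\rho(q)=q_{X'}$ defines a
continuous retraction of $U\cap\mathcal R(L')$ onto $F$.

\begin{lem}\label{lemslope}
The function $t\mapsto\log\det\big((1-t)q+t\rho(q)\big)$ has derivative at most
$-\sigma(q)/(2d)$ on $[0,1]$. If $q$ lies on the boundary of $U$, then
$\sigma(q)\geq\eta/(4\kappa)$.
\end{lem}

\begin{proof}
Write $\sigma=\sigma(q)$. By (\ref{eqq}) and Proposition \ref{propplant}(ii),
$$1\leq q(w_k)\leq q_X(w_k)+\frac{\sigma}{64}.$$
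Hence $\beta_k-X[u_k]\leq\sigma$ by (\ref{eqw}). By (\ref{eqhoffman}), the
differences between the free slacks of $q$ and of $\rho(q)$ have absolute
values adding up to at most $2\kappa\sigma$.

The segment from $q$ to $\rho(q)$ lies in $U$. There, Lemma \ref{lemlip} gives
$$|\lambda_{ij}(s)-\lambda_{ij}(s^0)|\leq4d\eta=\frac1{6\kappa d}.$$
By Lemma \ref{lembase}(iii), the derivative is at most
$$-\frac\sigma c+\frac{\sigma+2\kappa\sigma}{6\kappa d}\leq-\frac\sigma{2d}.$$

On the boundary of $U$, some slack differs by $\eta$ from its value in $s^0$.
If this slack is frozen, then $\sigma\geq\eta$. If it is free, then
$2\kappa\sigma\geq\eta/2$.
\end{proof}

We put
$$\mathcal R^*=\{q\in\mathcal R(L')\ \vert\ \det q<e^{\eta^2}\det q_0\},
\qquad N=U\cap\mathcal R^*.$$
We have $F\subset N$ by Lemma \ref{lembase}(ii) and (\ref{eqarrow}).

\begin{prop}\label{propcomp}
The set $N$ is a connected component of $\mathcal R^*$. It contains the segment
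from $q$ to $\rho(q)$ for every $q\in N$.
\end{prop}

\begin{proof}
The second assertion follows from Lemma \ref{lemslope} and the convexity of
$U\cap\mathcal R(L')$. Since $F$ is connected, so is $N$. Clearly $N$ is closed
in $\mathcal R^*$. If $q\in\mathcal R(L')$ lies on the boundary of $U$, then
Lemma \ref{lemslope} and (\ref{eqarrow}) give
$$\log\frac{\det q}{\det q_0}\geq\frac{\eta}{8\kappa d}
+\log\Big(1-\frac{\eta^2}{16}\Big)\geq3d\eta^2-\eta^2>\eta^2.$$
Thus $\mathcal R^*$ avoids the boundary of $U$, and $N$ is also open in
$\mathcal R^*$.
\end{proof}

\section{Enumerating dense overlattices}

This section follows Moshchevitin \cite{Mo1}. For a lattice $L'\subset E$, let
$V(L')$ be the volume of the ellipsoid $\{q_0\leq1\}$ divided by the covolume of
$L'$.

\begin{prop}\label{propdense}
For large $d$, the lattice $L$ of a system has at least
$e^{\frac12d^2\log d-O(d^2)}$ admissible overlattices $L'$ with one common value
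$V(L')\geq\frac1{72}$.
\end{prop}

\begin{proof}
The index of $A_d$ in $L$ is at most $p^M\leq2^d$, and $q_0(v)\leq1$ implies
$|v|\leq2$. Hence $V=V(L)$ is at most $d^{-d/2}e^{O(d)}$. By Bertrand's
postulate there is a prime $\ell$ with
$$\frac1{72V}\leq\ell\leq\frac1{36V}.$$
There are at least $\ell^{d-1}$ lattices $L'$ containing $L$ with index $\ell$.
They satisfy $V(L')=\ell V\geq\frac1{72}$, and every point of
$\frac1\ell L\setminus L$ lies in exactly one of them.

The covering radius of $(L,q_0)$ is at most $d$, since $L$ contains $d$
independent vectors of length at most $2$. Comparing volumes, we see that the
number of points of $\frac1\ell L$ with $q_0\leq1+\frac4c$ is at most
$$\ell^d\Big(1+\frac d\ell\Big)^d\Big(1+\frac4c\Big)^{d/2}V
\leq\ell^d\cdot2\cdot9\cdot V\leq\frac12\ell^{d-1}.$$
At least $\frac12\ell^{d-1}$ of these overlattices are thus admissible.
\end{proof}

\section{Proof of Theorem \ref{thmmain}}

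\begin{proof}
We take the system of Section \ref{sectpol} and a lattice $L'$ given by
Proposition \ref{propdense}. We set
$$\Delta_0=2^{-d}V(L'),\qquad\Delta_1=e^{-\eta^2/2}\Delta_0\geq2^{-d-7},
\qquad\Lambda_x=(L',q_{X(x)}).$$

The space $\mathcal L_d(\Delta_1)$ is the quotient by $\mathrm{GL}(L')$ of the
set of forms of minimum $1$ in $\mathcal R^*$. Scaling a form of $\mathcal R^*$
down to minimum $1$ keeps it in its connected component. The components of
$\mathcal R^*$ are open in $\mathcal R^*$ and are permuted by
$\mathrm{GL}(L')$. Their images in $\mathcal L_d(\Delta_1)$ are therefore open,
connected, and pairwise equal or disjoint. By Proposition \ref{propcomp}, the
image $\mathcal U$ of $N$ is a connected component of $\mathcal L_d(\Delta_1)$.

Assertion (i) follows from Propositions \ref{propface} and \ref{propiso}.
Assertion (ii) follows from Lemma \ref{lembase}(ii) and (\ref{eqarrow}).

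For $q\in N$ of minimum $1$, we let $H_t$ send the class of $(L',q)$ to the
class of $(L',(1-t)q+t\rho(q))$. This is well defined. Indeed, two such forms
in the same class differ by a map $\phi$ as in Proposition \ref{propiso}, and
$\rho(q\circ\phi)=\rho(q)=\rho(q)\circ\phi$. It is continuous because the
quotient map is open. The form $(1-t)q+t\rho(q)$ lies in $N$ and has minimum at
least $1$. By Lemma \ref{lemslope}, its determinant is smaller than $\det q$ if
$t>0$ and $q\notin F$. This proves (iii).

Finally, Proposition \ref{propiso} shows that at most $2(d+1)!$ lattices $L'$
lead to the same component $\mathcal U$. This factor is absorbed by the term
$O(d^2)$.
\end{proof}

\begin{rem}\label{remexplicit}
For $L'=L$ we lose the lower bound on $\Delta_1$, but we obtain an explicit
component satisfying (i)--(iii). By \cite[Theorem 10.5]{S}, one can take for
$\kappa$ an explicit integer whose logarithm is polynomial in the binary size of
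the inequalities defining $P$. The same holds for $R$. Conditions
(\ref{eqsystem}) hold then in a dimension $d$ of polynomial size, and Gram
matrices of the lattices $\Lambda_x$, for rational $x$, can be computed in
polynomial time.
\end{rem}

\section{Homotopy types}

\begin{lem}\label{lemhom}
Every finite simplicial complex $\mathcal K$ is homotopy equivalent to
$P^+=\{x\in P\ \vert\ |x|>1\}$ for some rational polytope $P$.
\end{lem}

\begin{proof}
We first replace $\mathcal K$ by a union of balls, by the argument of Niyogi,
Smale and Weinberger \cite{NSW}. Embed $\mathcal K$ in the open unit ball of
some $\R^{n-1}$, and let $Y$ be a compact regular neighbourhood of $\mathcal K$
in this ball, with smooth boundary. Every point $y\notin Y$ close to $Y$ has a
unique nearest point $y'\in Y$, depending continuously on $y$. Moreover, there
is a constant $A$ such that the unit vector $\xi$ pointing from $y'$ to $y$
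satisfies $\langle z-y',\xi\rangle\leq A|z-y'|^2$ for all $z\in Y$.

Choose a small rational $r>0$ with $8Ar\leq1$, and finitely many rational points
of $Y$ such that the open balls of radius $r/2$ around them cover $Y$. Let
$\Omega$ be the union of the open balls of radius $r$ with the same centres.
Consider $y\notin Y$ in the ball with centre $z$. Then $|z-y'|<2r$, so
$\langle z-y',\xi\rangle\leq r/2$. The distance from $y'+t\xi$ to $z$ is thus
increasing for $t\geq r/2$, and the points with $0\leq t\leq r/2$ lie in
$\Omega$ anyway. Hence $\Omega$ contains the segment from $y$ to $y'$. It
deformation retracts onto $Y$, which is homotopy equivalent to $\mathcal K$.

For small $r$, the closure of $\Omega$ lies in the open unit ball. Inverse
stereographic projection maps then $\Omega$ onto a union
$$\Omega'=\bigcup_j\{y\in\mathbb S^{n-1}\ \vert\ \langle y,v_j\rangle>1\}$$
of spherical caps, with rational vectors $v_j$. Let $P$ be their convex hull. We
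define $f:P^+\to\Omega'$ by $f(x)=x/|x|$. We define $f':\Omega'\to P^+$ by
taking for $f'(y)$ the barycentre of the vectors $v_j$ with weights
$\max(0,\langle y,v_j\rangle-1)$, so that $\langle y,f'(y)\rangle>1$.

The points $x$ and $f'(f(x))$ lie in the convex subset
$\{x'\in P\ \vert\ \langle x',f(x)\rangle>1\}$ of $P^+$. The points $y$ and
$f(f'(y))$ lie in the cap $\{y'\ \vert\ \langle y',f'(y)\rangle>1\}$, which is
geodesically convex and contained in $\Omega'$. Thus $f$ and $f'$ are inverse
homotopy equivalences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtop}]
We apply Theorem \ref{thmmain} to the polytope of Lemma \ref{lemhom} and put
$\delta=\Delta_0/\sqrt{1-\epsilon^2}$. Each set
$\mathcal U\cap\mathcal L_d(\delta)$ is open and closed in
$\mathcal L_d(\delta)$. By (ii) and (iii), it deformation retracts onto a copy
of $P^+$. It is therefore a connected component with the homotopy type of
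$\mathcal K$.
\end{proof}

\section{Fields of definition}

We fix a number field $K\subset\R$. Given a positive definite symmetric matrix
$G$ with entries in $K$, let $\mathcal S(G)$ be the space of rational symmetric
matrices $S$ with $\tr(SG)\in\Q$. We call $G$ \emph{critical} if $G^{-1}$ lies
in the real span of $\mathcal S(G)$. Rational positive definite matrices are
critical. Block sums and rational changes of basis preserve this property.

\begin{lem}\label{lemcrit}
There is a critical matrix whose entries generate $K$.
\end{lem}

\begin{proof}
Let $J$ be the kernel of the multiplication $K\otimes_\Q K\to K$. It is spanned
over $K\otimes1$ by the elements $\partial a=a\otimes1-1\otimes a$. We have
$J=J^2$, since $K\otimes_\Q K$ is a product of fields. By polarisation, $J$ is
spanned over $\Q$ by the elements $(t\otimes1)(\partial a)^2$ with $t,a\in K$.

To a positive definite matrix $G$ of size $n$ over $K$ we associate
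$$\Phi(G)=\sum_{i,j}(G^{-1})_{ij}\otimes G_{ij}-n\in J.$$
The map $\Phi$ is additive on block sums. We claim that a $\Q$-linear map
$\psi:J\to\R$ which is non-negative on all values of $\Phi$ is zero. For
$a,t\in K$ with $t>0$ we have
$$\Phi\begin{pmatrix}1&a\\a&a^2+t^{-1}\end{pmatrix}
=t\otimes t^{-1}-1+(t\otimes1)(\partial a)^2.$$
Multiplying $a$ by large integers, we see that the $\Q$-linear map
$t\mapsto\psi((t\otimes1)(\partial a)^2)$ is non-negative for $t>0$. It is thus
a multiple of the inclusion $K\subset\R$. This gives
$\psi((t\otimes1)z)=t\psi(z)$ for all $t\in K$ and $z\in J$. Replacing $G$ by
$G^{-1}$ exchanges the two tensor factors, so we have also
$\psi((1\otimes t)z)=t\psi(z)$. Hence $\psi$ vanishes on $J^2=J$, as claimed.

The convex cone generated by the values of $\Phi$ is therefore $J\otimes\R$.
Let $\omega>0$ generate $K$, and view it as a matrix of size $1$. Then
$-\Phi(\omega)$ is a non-negative rational combination of values of $\Phi$.
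Clearing denominators, we get a block sum $G$ which has a block $\omega$ and
satisfies $\Phi(G)=0$.

Write $G=\sum_{0\leq i<[K:\Q]}\omega^iG_i$ with rational matrices $G_i$. The
equation $\Phi(G)=0$ gives $\tr(G^{-1}G_i)=0$ for $i\geq1$. Since
$\mathcal S(G)$ is the rational orthogonal complement of these matrices $G_i$,
the matrix $G$ is critical.
\end{proof}

In the rest of this section, implied constants depend only on $K$.

\begin{lem}\label{lemnorm}
There is an integer $b\geq2$ such that the following objects exist for every
large $d$: a matrix $X\in Z$ whose entries are $O(d^{-2})$ and generate $K$, a
bounded number of vectors $u_k\in\Q^B$ with $|u_k|_1\leq\frac18$, and real
numbers $0<\mu_k=O(d^{-2})$. They satisfy two conditions.
\begin{enumerate}
\item[(i)] The numbers $\beta_k=X[u_k]$ are rational, and all $u_k,\beta_k$ have
a common denominator $d^{O(1)}$.
\item[(ii)] The matrix $(1+X)^{-1}-\sum_k\mu_ku_ku_k^{\top}$ is diagonal.
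\end{enumerate}
\end{lem}

\begin{proof}
Let $G$, of size $n$, be given by Lemma \ref{lemcrit}. We round the coordinates
of $G^{-1}$ in a fixed basis of $\mathcal S(G)$ to multiples of $d^{-2}$ and
rescale. This gives $S\in\mathcal S(G)$ with $S=G^{-1}+O(d^{-2})$ and
$\tr(SG)=n$.

Diagonalising $S$ over $\Q$ and using Lagrange's four-square theorem with
quaternion matrices, we write $S^{\oplus4}=QQ^{\top}$ with $Q$ square and
rational. The critical matrix $Q^{\top}G^{\oplus4}Q$ has the eigenvalues of
$SG$, each repeated four times. Adding an identity block, we obtain a critical
matrix $G'=1+O(d^{-2})$ whose size $m$ is a fixed power of $4$ and whose trace
is $m$.

Let $(h_{ir})$ be a Hadamard matrix of size $m$. Denote by $e_j^{(r)}$, for
$j,r\in\Z/m\Z$, the $j$-th basis vector in the $r$-th block of
$(G')^{\oplus m}$. The vectors $m^{-1/2}\sum_rh_{ir}e^{(r)}_{j+r}$ form a
rational orthonormal basis, and $(G')^{\oplus m}$ takes the value
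$\tr(G')/m=1$ on each of them. In this basis, $(G')^{\oplus m}$ becomes a
critical matrix $1+X'$. The matrix $X'$ has zero diagonal, and its entries are
$O(d^{-2})$ and generate $K$.

Let $Y=O(d^{-2})$ be the off-diagonal part of $(1+X')^{-1}$. All rational
diagonal matrices belong to $\mathcal S(1+X')$. Hence $Y$ lies in the real span
of the matrices with zero diagonal in $\mathcal S(1+X')$. We choose an
orthogonal rational basis of this space and adjust scales and signs. We get
$$Y=\sum_jy_jY_j,\qquad0<y_j=O(d^{-2}),\qquad\tr(X'Y_j)\in\Q,$$
where the largest absolute value of an entry of $Y_j$ is $1$. The matrix
$Y_j+m^2\cdot1$ has size $m^2$ and is diagonally dominant. It is thus a
non-negative rational combination of the matrices $e_ie_i^{\top}$ and
$(e_i\pm e_l)(e_i\pm e_l)^{\top}$. By Lagrange's theorem,
$$Y_j+m^2\cdot1=\sum_{r\in\Z/T\Z}v_{j,r}v_{j,r}^{\top}$$
with bounded rational vectors $v_{j,r}$ and a fixed integer $T$.

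We put $X=(X')^{\oplus T}$ and take for the vectors $u_k$ the family
$$\theta(\pm v_{j,r+1},\dots,\pm v_{j,r+T}),$$
indexed by $j$, $r$ and all choices of signs. Here $\theta>0$ is a fixed small
rational number. Each such vector satisfies $X[u_k]=\theta^2\tr(X'Y_j)\in\Q$.
For fixed $j$, the average of $u_ku_k^{\top}$ is
$\frac{\theta^2}{T}(Y_j+m^2\cdot1)^{\oplus T}$. This gives (ii) with
$\mu_k=2^{-T}\theta^{-2}y_j$.

After the initial rounding we have used only a bounded number of arithmetic
operations and decompositions into four squares. All numerators and
denominators are therefore $d^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmfield}]
For large $d$, the pairs $(u_k,\beta_k)$ of Lemma \ref{lemnorm} satisfy
(\ref{eqsystem}). Let $L$ be the lattice of this system. The slacks $s$ of $q_X$
satisfy $\|s-s^0\|=O(d^{-2})$, so $q_X\in W$. By Lemma \ref{lemspecial} and
(\ref{eqw}), the lattice $(L,q_X)$ has minimum $1$, and its minimal vectors are
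the frozen roots and the vectors $\pm w_k$. Its field of definition is $K$.

The differential of $\log\det$ at $q_X$ is
$h\mapsto\sum_{i<j}\lambda_{ij}(s)h(r_{ij})$. Using (\ref{eqh}), we rewrite it
as
$$h\longmapsto\sum_k\frac{\mu_k}gh(w_k)+\sum_{i<j}\lambda'_{ij}h(r_{ij}),
\qquad\lambda'_{ij}=\lambda_{ij}(s)+\sum_k\frac{\mu_k}gw_{k,i}w_{k,j}.$$
For a free pair, Lemma \ref{lembase}(i) and (ii) give
$\lambda_{ij}(s)=-\frac1g((1+X)^{-1})_{ij}$, so $\lambda'_{ij}=0$ by Lemma
\ref{lemnorm}(ii). For a frozen pair, Lemmas \ref{lemlip} and
\ref{lembase}(iii) give $\lambda'_{ij}\geq\frac1c-O(d^{-2})>0$. The lattice
$(L,q_X)$ is thus eutactic.
\end{proof}

\section{Algorithmic aspects}

\begin{proof}[Proof of Theorem \ref{thmhard}]
Given two satisfying assignments of a 3-CNF formula, it is PSPACE-complete to
decide whether one can pass from the first to the second through satisfying
assignments, changing one variable at a time \cite{GKMP}. We reduce this problem
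to ours. We may assume that there are $n\geq3$ variables and that no variable
occurs twice in a clause.

We encode truth values by $\pm1$, so that literals become linear forms
$\pm x_i$. Let $P\subset[-1,1]^n$ be defined by one inequality
$l_1+\dots+l_k\geq2-k$ for each clause with literals $l_1,\dots,l_k$. The points
of $P\cap\{\pm1\}^n$ are the satisfying assignments. They maximise $|x|$ on $P$.
We put $P^*=\{x\in P\ \vert\ |x|^2>n-2\}$.

An edge of the cube joining two satisfying assignments lies in $P^*$.
Conversely, let $x\in P^*$. At most one coordinate of $x$ vanishes. Moreover,
every closed orthant containing $x$ is the orthant of a satisfying assignment.
Otherwise some clause would have $l_i(x)\leq0$ for all $i$. This would give
$\sum_il_i(x)^2\leq\sum_i|l_i(x)|\leq k-2$ and $|x|^2\leq n-2$.

Thus $P^*$ is covered by the closed orthants of the satisfying assignments, and
two different such orthants meet in $P^*$ only if the assignments differ in one
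variable. It follows that two satisfying assignments are joined by single
changes if and only if they are joined by a path in $P^*$.

We now construct the lattices $\Lambda_x$ of Remark \ref{remexplicit} in
polynomial time. The two assignments give extreme lattices. The quantity
$\min(\Lambda_x)^d/\det(\Lambda_x)$ equals $\gamma_0/(1-\epsilon^2|x|^2)$ for a
rational number $\gamma_0$, which is computable in polynomial time. We take
$\gamma=\gamma_0/(1-\epsilon^2(n-2))$. A path as in the theorem stays in the
component $\mathcal U$, and $H_1$ maps it to a path in
$\{\Lambda_x\}_{x\in P^*}$. Such a path exists therefore if and only if the two
assignments are joined in $P^*$.
\end{proof}

\end{document}
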